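# Optimal quantum memories from engineered dissipation on a line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Engineered dissipation can protect quantum information without external measurements or a clock. We determine how much it can store and for how long. We construct a time-independent, purely dissipative master equation with nearest-neighbour terms on a chain of $N$ sites of fixed dimension. It stores a number of qubits proportional to $N$, with error at most $(1+t)\varepsilon^{cN}$ at time $t$, under any local noise of strength $\varepsilon$ below a constant threshold. The noise may be coherent, time dependent and non-Markovian, and it also acts on all control degrees of freedom. The capacity and the lifetime exponent are optimal up to constant factors. The couplings vary along the chain.

## I. Introduction

A many-body system can preserve quantum information in several ways. A fault-tolerant circuit removes errors on an external schedule, and works even on a line [1, 2]. A self-correcting Hamiltonian relies instead on a cold bath, and examples are known in four and three dimensions [3–5]. Pastawski, Clemente and Cirac proposed a third way, a fixed engineered coupling to an environment [6]. They gave numerical evidence for a local scheme in four dimensions, and a proof for a nonlocal concatenated scheme under Pauli noise. They asked whether local schemes exist in two or three dimensions.

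The closest later result is due to Dünnweber, Styliaris and Trivedi [7], who prove a threshold for a translation-invariant automaton in two dimensions, in discrete time. They outline a continuous-time version. Its proof, general perturbations of the generator, one dimension and constant rate are left open. Drechsler, Oreg and Aharonov prove a threshold for synchronous and periodically driven versions of the four-dimensional scheme under Pauli noise [8]. Other low-dimensional constructions use a prescribed schedule [9], noiseless classical processing [10], or a noiseless global clock [11]. Gidney and Bergamaschi, building on Ref. [12], obtain constant rate on a line with a scheduled circuit [13].

Here we prove that a time-independent generator on a line achieves constant rate together with a lifetime exponential in the total number of sites. We know of no earlier geometrically local, clock-free memory with this performance in any dimension. Unlike the automaton of Ref. [7], ours is not translation invariant.

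Several ingredients are borrowed. Hierarchies of noisy machines go back to Cirel'son and Gács [14, 15]. Our control uses self-stabilizing tokens [16], flag-and-turn locks [17], and a counter in the spirit of robust Gray codes [18]. We use repeated syndrome extraction [19], quantum Reed–Solomon codes [20], concatenated decoding [21], and a local decoder for quantum Tanner codes [22, 23]. The treatment of non-Markovian noise follows Refs. [24, 25]. The new parts are an asynchronous simulation step, and a memory hierarchy that loses only a constant factor in the error exponent over all its levels.

Section II states the result. Section III explains why two direct constructions fall short. Section IV describes the memory and derives the theorem from three propositions, which are proved in the appendices.

## II. Statement of the problem

Consider $N$ sites of dimension $d$ on a line and an environment of arbitrary finite dimension. They evolve under

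$$
\dot\rho=\sum_e\big[T_e(\rho)-\rho\big]+\sum_e\mathcal V_e(t)(\rho)+\mathcal L_{\rm env}(t)(\rho). \tag{1}
$$

The sums run over nearest-neighbour edges. The first term is the engineered dissipation, in which $T_e$ is a fixed channel on the two sites of $e$.

Each noise term $\mathcal V_e(t)$ is a Lindblad generator on these two sites and the environment, possibly with a Hamiltonian part, and satisfies $\|\mathcal V_e(t)\|_\diamond\le\varepsilon$. The generator $\mathcal L_{\rm env}$ acts on the environment alone and is unrestricted. Time dependence is piecewise continuous. The environment starts in any state uncorrelated with the input, and $\Lambda_t$ denotes the resulting channel on the chain.

**Theorem.** *There are positive constants $d,c,\varepsilon_0,N_0$ with the following property. For every $N\ge N_0$ there are channels $T_e$, an isometric encoding $\mathcal E$ of at least $cN$ qubits, and a readout channel $\mathcal D$, such that*

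$$
\|\mathcal D\circ\Lambda_t\circ\mathcal E-\mathrm{id}\|_\diamond\le(1+t)\,\varepsilon^{cN} \tag{2}
$$

*for all $t\ge0$ and all noise of strength $0<\varepsilon\le\varepsilon_0$. The maps $T_e$, $\mathcal E$ and $\mathcal D$ do not depend on $t$ or on the noise.*

As usual for a memory, the encoding and the single final readout are ideal. Nothing intervenes between them.

Both scalings are optimal. The chain holds at most $N\log_2d$ qubits. For the lifetime, take any engineered generator $\sum_l\Gamma_l(T_l-\mathrm{id})$ with channels $T_l$, local or not, and $\sum_l\Gamma_l\le N$. Let each site depolarize at rate $\varepsilon\le1$. In a unit of time, the probability that every site is depolarized and no $T_l$ acts is at least

$$e^{-N}(1-e^{-\varepsilon})^N\ge(\varepsilon/6)^N .$$

This event erases the input. The best lifetime is therefore $(1/\varepsilon)^{\Theta(N)}$ for small $\varepsilon$.

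## III. Straightforward constructions

This section is motivation and is not used in the proof.

### A. Removing the clock from a circuit

One can give each site a cyclic counter and let it advance when its neighbours have caught up. On a line, a single fault can then shift one half of the chain by a full period relative to the other, and no local comparison detects this. We instead use independent processors that never wait for each other. They share data under a lock, and each tolerates small jumps of its own program counter.

### B. Concatenating codes

A level with relative redundancy $\eta$ keeps only a fraction of order $\eta$ of the error exponent. Constant rate requires the redundancies to be summable, so plain concatenation gives an exponent $o(N)$.

We ask less of the intermediate codes. When one of them fails, it must leave an error whose size is comparable to the number of faults responsible. Three codes of constant redundancy then remove what remains.

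## IV. Local dissipative protection in 1D

### A. Scales

Let $n_0$ be a large power of two and $n_{j+1}=n_j^9$. Let $J$ be the least index with $n_{J-1}\ge\log_2N$, and put $m=n_{J-1}$. For large $N$ we have $\log_2N\le m\le(\log_2N)^9$. When comparing a *lower* level $j$ with the *upper* level $j+1$, we write

$$
n=n_j,\quad M=n^8,\quad D=n^7,\quad u=n^4,\quad \theta=n^3,\quad s=n^{81},\quad Q=n^{c_1}.
$$

The symbols $C,c_0,c_1,c_2,r_0$ denote absolute constants, and $C$ may change from line to line. We choose $n_0$ after these, and $\varepsilon_0,N_0$ last.

A level-$j$ *word* consists of $k_j$ qubits, with $k_0=n_0$. An upper word is encoded in $M$ lower words. Appendix A assigns to each Pauli error $E$ on a word a subadditive *size* $|E|\le n_j$. It also defines a group of harmless, or *neutral*, errors, which is trivial for $j<J$.

### B. Machines and defects

A *level-$j$ machine* is a row of an even number of cells. Each cell has a register of bits and qubits. Each odd cell also has a memory of $A_j$ *slots*, each holding one word. A cell occupies $\ell_j$ physical sites, where

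$$\ell_0=1,\qquad \ell_{j+1}=Q\ell_j,\qquad A_j=n_0\ell_j/n_j .$$

Each edge has a fixed *move*. This is a circuit on the two registers, of size and width at most $n_j^{c_0}$. It consists of classical gates and the following operations, each conditioned on a bit:

- the gates $X$, $Z$ and CNOT;
- measurement followed by reset, in the $X$ or $Z$ basis;
- at most one *access*, which swaps a field of $k_j$ qubits with the slot addressed by a field of bits.

An *execution* on $[0,t]$ is a finite time-ordered list of events, starting from definite bit values. An event is one of the following:

- a move, with specified measurement outcomes;
- a *register fault*, which applies a Pauli operator to one register and changes its bits arbitrarily;
- a *slot error*, which applies a Pauli operator to one slot.

An execution defines a linear map. Events may share a time, in a specified order.

For the analysis, time is divided into *units* of length $\tau_j$. A *box* is one cell during one unit, and distances are measured in cells and units. A *stall* is an edge together with a complete unit in which that edge does not move.

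Register faults and stalls are *control defects*, and have *price* $\pi_j=n_j^{10}$. A non-neutral slot error $E$ is a defect of price $\max(1,|E|)$.

### C. Main statements

**Proposition 1 (level reduction).** *For every upper machine there are a lower machine, an encoding isometry $V_j$, a channel $\mathcal D_j$ and an integer ratio $\tau_{j+1}/\tau_j\le n^{c_2}$ with the following property. For every lower execution $X$ and Kraus operator $K$ of $\mathcal D_j$, the map $KXV_j$ is a linear combination of upper executions on the same time interval. In each of them, every upper defect can be assigned a set of lower defects, its payers, such that:*

1. *the payers lie within upper distance $r_0$ of the defect, and their total price exceeds $u$;*
2. *the price of each upper defect can be split among its payers so that, in total, no lower defect pays more than $1+1/n$ times its own price.*

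**Proposition 2 (top level).** *There is a level-$J$ machine with $2\lfloor N/2\ell_J\rfloor$ cells, an encoding $V_J$ of at least $N/C$ qubits, a channel $\mathcal D_J$ and an absolute constant $\delta_1>0$ with the following property. Time is divided into epochs of $2^{Cm}$ units. If the defects of an execution $X$ have total price at most $\delta_1N$ in each epoch, then $KXV_J$ is a multiple of the identity for every Kraus operator $K$ of $\mathcal D_J$.*

Start with the machine of Proposition 2 and apply Proposition 1 down to level 0. The cells are now physical sites of constant dimension. The channel $T_e$ measures the bits of the two sites and applies the move of $e$. Unused sites idle and are counted as environment. We encode with $V_0\cdots V_J$ and read out with $\mathcal D=\mathcal D_J\circ\cdots\circ\mathcal D_0$.

In Eq. (1), the channels $T_e$ act at the times of independent Poisson processes of rate one. Condition on these times and expand in a Dyson series in the $\mathcal V_e$. Set $\tau_0=\ln(1/\varepsilon)$, a choice that enters only the analysis.

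For a level-0 box $B$, consider the edge to the right of its cell. Let $y_B$ count the insertions of $\mathcal V_e$ on this edge during the unit, plus one if it stalls. Define

$$
w_0(B)=3\pi_0y_B,\qquad W(B')=\sum_{B\subset B'}w_j(B),\qquad
w_{j+1}(B')=\begin{cases}W(B')&\text{if }W(B')\ge\theta,\\0&\text{otherwise.}\end{cases} \tag{3}
$$

A term of the series is *good* if the sum of $w_J$ over each epoch is at most $\delta_1N/6$.

Expand each insertion in operators $|b'\rangle\langle b|\otimes(\text{Pauli})$, where $b,b'$ are bit values. Every term becomes a combination of maps $\rho\mapsto X\rho X'^\dagger$, tensored with maps on the environment. Here $X$ and $X'$ are level-0 executions. One insertion gives two register faults and at most one slot error, of total price at most $3\pi_0$.

**Proposition 3.** *(a) For a good term, all level-$J$ executions obtained by iterating Proposition 1 satisfy the hypothesis of Proposition 2.*

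*(b) The sum of all other terms, averaged over the Poisson times, has diamond norm at most $(1+\eta)^{1+t}-1$, where $\eta=e^2\varepsilon^{\delta_1N/(144\pi_0)}$.*

*Proof of the theorem.* By Propositions 1, 2 and 3(a), the good terms contribute $z\cdot\mathrm{id}$ to $\mathcal D\circ\Lambda_t\circ\mathcal E$ for some scalar $z$. Let $\beta$ be the diamond norm of the remainder. Trace preservation gives $|z-1|\le\beta$, so the error is at most $2\beta$.

If $(1+t)\eta\le1$, Proposition 3(b) bounds the error by $4(1+t)\eta$. Otherwise that bound is trivial. For large $N$, the prefactor is absorbed by decreasing $c$. ∎

## V. Conclusions and perspectives

Fixed nearest-neighbour dissipation on a line attains the best possible scaling of both capacity and lifetime. It needs no clock, no reliable classical component and no special form of the local noise.

The result is an existence theorem, and we have not tried to make the local dimension or the threshold practical. The channels $T_e$ depend on $e$ and $N$. It remains open whether a translation-invariant generator can satisfy Eq. (2), and whether a simple one can.

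## Appendix A: Word codes

### 1. Construction

Identify the $X$ errors on $k$ qubits with the elements of $\mathbb F=\mathrm{GF}(2^k)$. Do the same for $Z$ errors, using the trace-dual basis. Let $\alpha_1,\dots,\alpha_M$ form an additive subgroup of $\mathbb F$, so that $\sum_a\alpha_a^i=0$ for $0\le i\le M-2$. The Reed–Solomon checks on an error string $x\in\mathbb F^M$ are

$$\sum_a\alpha_a^ix_a,\qquad 0\le i<D .$$

The checks for $X$ and $Z$ errors commute whenever $D\le M/2$, because the power sums vanish. Any $D$ columns of the check matrix are independent. Hence a nonzero string with zero syndrome has weight greater than $D$, and every syndrome is produced by a string on the first $D$ entries. Strings of weight at most $D/2$ can be decoded in polynomial time.

For $j+1<J$, the upper word is the logical content of $M$ lower words under both families of checks. Then $k_{j+1}=(1-2/n)Mk_j$, so $k_j\ge0.98n_j$ for $j<J$.

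The first $D$ of the $M$ words are called *free*. Unfolding all encodings represents a level-$j$ word on $n_j$ positions. A position is free if it lies in a free word at some level. At most $1\%$ of the positions are free.

The size $|E|$ is the least number of non-free positions in the support of a Pauli representative of $E$ that commutes with all checks. All codes are CSS, so the $X$ and $Z$ parts of $E$ have size at most $|E|$.

The last step differs slightly. Apply a CNOT circuit to each level-$(J-1)$ word and split its $k=k_{J-1}$ qubits into a *$Z$-part* and an *$X$-part*, of $\lfloor k/4\rfloor$ qubits each, and a *core*. Choose the circuit so that

- every nontrivial $X$ error of size at most $m/200$ acts nontrivially on the $Z$-part, and
- every such $Z$ error acts nontrivially on the $X$-part.

Such a circuit exists. There are at most $2^{0.01m}2^{h(1/200)m}\le2^{0.06m}$ errors of each type, where $h$ is the binary entropy. For a uniformly random invertible binary matrix, each violates the condition with probability at most $2^{-\lfloor k/4\rfloor}\le2^{-0.24m}$.

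The level-$J$ code imposes Reed–Solomon checks on four strings: the $X$ errors on the $Z$-parts, the $Z$ errors on the $X$-parts, and both types on the cores. The neutral errors are generated by $Z$ operators on the $Z$-parts and $X$ operators on the $X$-parts.

### 2. Decoding

The *weak decoder* is used at every level. If each of the syndromes is explained by a string of weight at most $u$, it applies those strings. Otherwise it clears all syndromes by acting only on the free words.

**Lemma 1.** *Let errors $E_1,\dots,E_M$ act on the lower words, with $b$ of them nontrivial. Let $E'$ be the upper error left by the weak decoder. If $b\le u$, then $E'$ is neutral. If $E'$ is not neutral, then $|E'|\le\sum_a|E_a|+b/n$.*

*Proof.* If the decoder finds the true strings, as it does for $b\le u$, the remainder is neutral. If it acts on the free words, it adds nothing to the size. Otherwise it has found a wrong string of weight at most $u$, which requires $b>D-u$. It then changes at most $4u$ words, adding size at most $4un\le b/n$. ∎

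The *strong code* is a subcode of the level-$J$ word. Its $Z$-parts are in $|0\rangle$, its $X$-parts are in $|+\rangle$, and its cores satisfy $M/4$ Reed–Solomon checks of each type. It encodes $\kappa\ge n_J/5$ qubits, and neutral errors stabilize it.

**Lemma 2.** *The strong code has a decoder that always returns to the code space and corrects every error of size at most $10^{-4}n_J$. It runs in $2^{Cm}$ steps, each a circuit of size polynomial in $m$.*

*Proof.* Undo the level-$J$ decoding to expose the $M$ lower words, and measure their $Z$-parts and $X$-parts in the corresponding bases. For each word and error type, search the $2^m$ representatives for an error of size at most $m/400$ with the observed syndrome. By the choice of the CNOT circuit, this corrects every word whose error has at most that size.

At most $M/25$ non-free words have a larger error, and there are $D\le M/25$ free words. Reed–Solomon decoding of the cores up to $M/8$ errors removes the rest. Whenever a search or decoding fails, clear the syndrome with an arbitrary Pauli operator. ∎

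## Appendix B: Self-stabilizing control

### 1. Heads

A *track* is a reserved field in $L$ consecutive cells. In each cell it holds an arrow, $\to$ or $\leftarrow$, or a *head* with an internal state and a direction. A move on an edge applies the first applicable rule:

1. A right-moving head in the left cell moves right, overwrites the field there, and leaves $\to$ behind.
2. A left-moving head in the right cell does the mirror image.
3. A pair $\to\leftarrow$ is replaced by a head in the left cell, followed by $\leftarrow$.

In an end cell, every arrow and every head is read as pointing inward.

A *trip* takes a head from the left end to the right end and back. The head may read the bits that it passes. It may make one *write*, which is an operation on the data of one cell or on one slot. A flag, cleared only at the left end, enforces this limit.

A phase counter in the head groups trips into *transactions*. Only a constant number of phases allow a write, and the head's workspace is reset at the start of each transaction.

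Call heads and pairs $\to\leftarrow$ *tokens*. A transaction is *proper* if it starts with a single token and no register fault occurs on the track until it ends. All writes outside proper transactions are *stray*.

**Lemma 3.** *A time interval with $f$ register faults on the track contains at most $C(f+L)$ stray writes. The bound is $Cf$ if the interval begins and ends with a single token at the start of a transaction. After $CL$ units without control defects there is a single token, and each further trip takes at most $CL$ units until the next defect.*

*Proof.* The end conventions ensure that there is always a token. Tokens cannot cross, and moves never increase their number. Regard a fault as destroying any token at its cell and creating at most one. Each token makes at most two incomplete trips.

Complete trips are disjoint in time. Indeed, a head that leaves the left end during another head's trip lies to its left, so they cannot both finish. A complete trip also eliminates every other token that was present at its start.

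Call a complete trip clean if it starts with one token and contains no fault. Every other complete trip can be charged to a distinct fault or eliminated token. Hence the number of trips that are not clean is at most $C(f+L)$, or $Cf$ under the stronger hypothesis. Each contributes at most one write. Faults and these trips cut the clean trips into runs, and each run contains at most two partial transactions. This proves both bounds, since for $f=0$ the stronger hypothesis makes every transaction proper.

Without control defects, every edge moves in every unit. Some token survives throughout, and it completes a trip within $CL$ units. ∎

### 2. Programs

Each lower cell holds an *item* consisting of one bit and $k_j$ qubits. A *replicated bit* occupies $R$ consecutive items and is read by majority. Here $R$ is odd and is a sufficiently large constant multiple of $s$, up to rounding.

An *instruction* reads at most $n$ single or replicated bits. Depending on a constant-size formula in them, it does one of the following:

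- overwrites one bit;
- applies a one- or two-qubit operation from Section IV B;
- exchanges the qubits of an item with the lower slot addressed by the bits read.

A *program* is a cyclic list of $P\le Q$ instructions, each hardwired into the moves at a different cell. A head fetches and performs an instruction in a constant number of trips, carrying operands as needed.

The program counter has $P$ bits, in distinct cells that lie only on this track. Its codewords are $1^i0^{P-i}$ for index $i$ and $0^i1^{P-i}$ for index $P+i$, where $0\le i<P$. Their Hamming distance equals the cyclic distance of the indices in $\mathbb Z_{2P}$.

A transaction finds a nearest codeword, which requires only running sums. If the counter differs from it, the transaction repairs one bit. Otherwise it performs the instruction whose number is the index modulo $P$, and advances the counter.

For the analysis, keep an *expected* index $\phi$. Suppose a proper transaction performs index $\phi+\delta$, with $-P<\delta\le P$.

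- If $\delta\ge0$, the preceding $\delta$ instructions are *skipped*, this one is *scheduled*, and $\phi$ becomes $\phi+\delta+1$.
- If $\delta<0$, this instruction is *spurious* and $\phi$ is unchanged.

A *glitch* is a register fault on the track, a stray write, or a skipped or spurious instruction. The track is *at rest* if it has one token, at the start of a transaction, and its counter is the codeword of $\phi$.

**Lemma 4.** *Let $L\le3Q$. An interval with $f$ register faults has at most $C(f+Q)$ glitches, and at most $Cf$ if it begins and ends at rest. The track comes to rest within $CQ^2$ units free of control defects.*

*Proof.* A fault or stray write changes at most one counter bit. Each repair lowers the distance to the code by one. So the number of repairs is at most the number of faults and stray writes plus the initial distance.

Now consider the distance between the counter and the codeword of $\phi$. Each fault, stray write or repair raises it by at most one. Each skipped or spurious instruction lowers it by one. Both distances are at most $P$, and they vanish at rest. Lemma 3 now gives the bounds.

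Without defects, once there is a single token, at most $P$ repairs and $P+1$ instructions bring the track to rest. ∎

From now on we fix all bit values and measurement outcomes, and expand operators in Pauli operators. Terms inconsistent with the outcomes vanish.

In each term, the program runs as scheduled, and each glitch inserts Pauli operators and bit changes on a constant number of items or slots. This includes skipped instructions, because any operator is a combination of a given gate or measurement operator multiplied by Paulis on both sides. A Pauli inserted while an instruction is in progress propagates only to its operands. Scratch qubits remain unentangled from the data in each term.

## Appendix C: Proof of Proposition 1

### 1. Layout and elementary procedures

Each upper cell becomes a *block* of $Q$ lower cells. Odd blocks are *servers* and even blocks are *clients*. A server has a program, and a track covering its own block and the adjacent clients. Thus each lower cell lies on at most two tracks.

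A server alone can access the lower memories in its own block and the block to its right. Their $QA_j$ slots, grouped in sets of $M$, encode its $A_{j+1}$ upper slots.

Each bit of an upper register is stored as a replicated bit. Each qubit is stored in a planar surface code of distance $R$, with one code qubit per item. This CSS code has checks of weight at most four and polynomial-time minimum-weight decoding [3]. The isometry $V_j$ applies these encodings and puts every track at rest at the start of its program.

We use four procedures. Their properties hold whenever the whole session containing them (defined below) has at most $s$ glitches.

*Classical logic.* Each replica of an output is computed separately from the majorities of the inputs. Only glitches produce wrong replicas, so all majorities remain correct.

*Agreement.* Sweep $s+1$ times through the replicas of a bit, replacing each by the current majority. One sweep has no glitch and makes them unanimous. If all but $Cs$ replicas agreed initially, that value is kept.

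To *decide* a test, evaluate it afresh for each replica and then run agreement. The result equals the outcome of at least one scheduled evaluation. Measurement outcomes are converted to replicated bits in this way.

*Error correction.* Measure all checks, each with a fresh ancilla, for $(s+1)^2$ rounds. At most $s$ rounds contain a glitch, so some $s+1$ consecutive records coincide. Take the first such run and apply a minimum-weight correction for its record.

One round in that run has no glitch, so the record was the true syndrome at that time. Each glitch affects at most $C$ code qubits. Therefore any input Pauli error is converted into a logical Pauli, together with an error on at most $Cs$ positions caused by glitches in this procedure. If the $X$ or $Z$ part of the input error has weight at most $Cs$, the corresponding logical part is trivial.

*Encoded operations.* Gates and measurements are transversal, so they do not enlarge the set of affected positions, taken over all code blocks. This set has size at most $Cs$, and measurements are decoded correctly. A reset prepares a product state and runs error correction. This works because $|0\cdots0\rangle$ is a combination of $Z$ errors on $|\bar0\rangle$, and similarly for $|\bar+\rangle$.

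### 2. Visits to the memory

A *visit* to an upper slot loads its $M$ lower words into a buffer of items, applies the weak decoder, re-encodes, and stores them back. It uses $2M$ exchange instructions. A visit that does nothing else is a *refresh*.

An access includes one more step between decoding and re-encoding. Each qubit of the word is encoded into a scratch surface code and error-corrected. It is then swapped transversally with the register field, and the scratch code is decoded.

Because of this error correction, the register still has at most $Cs$ affected positions. Glitches in the unprotected parts of the visit amount to arbitrary Pauli errors on the slot just before and just after it.

### 3. Sessions

Each client holds a replicated *turn* bit and one replicated *flag* for each adjacent server. A server's program consists of one *session* for each adjacent client:

1. Decide *want* from the test "the turn names me".
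2. Set my flag to *want*.
3. Decide *go* from the test "*want* $=1$ and the other flag is $0$".
4. If *go* $=1$:
   - (a) run agreement and error correction on both upper registers and on a replicated refresh address;
   - (b) perform the encoded upper move;
   - (c) refresh the addressed slot and increment the address cyclically.
5. If *go* $=1$, set the turn to the other server. Set my flag to $0$.

For the last client, which has only one neighbour, *go* is fixed to $1$ and only step 4 is used.

We check the sizes. A head stores a constant number of items, and at most $Cn$ numbers of $C\log Q$ bits each. When $\log_2Q\le n$, the lower moves therefore have size at most $n^{c_0}$, with $c_0$ independent of $c_1$. We take $c_0$ large enough for Appendix D as well.

The upper moves have size at most $n^{9c_0}$, and all the procedures have polynomial cost. So the program and its items fit in a block for some absolute $c_1\ge81$. Finally, $\log_2Q\le n$ holds for large $n_0$.

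The channel $\mathcal D_j$ acts at time $t$. For each server in turn, it applies the rules of that track until there is one token and $P+1$ consecutive instructions have been performed in proper transactions. It then continues to the end of a session. By Lemmas 3 and 4, this terminates from any state and leaves the track at rest.

We regard these steps as part of the execution, taking no time. Finally, $\mathcal D_j$ performs step 4(a) and the weak decoder ideally, inverts the encodings, and discards the scratch space.

A session is *heavy* if, during it, its server and the client's other neighbour have more than $s$ glitches in total. Otherwise it is *light*. A light session has a definite value of *go*, and is *active* if this value is $1$. A light inactive session does not operate on the data.

**Lemma 5.** *(a) Two light active sessions on the same client do not overlap in step 4.*

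*(b) A heavy session with $g$ glitches overlaps at most $C(1+g/s)$ light active sessions of the other server on that client. The same holds for any portion of it.*

*(c) While both neighbours of a client run without glitches, each has an active session on it within every $C$ cycles of the slower program.*

*Proof.* (a) Suppose they overlap, and take the session that finishes step 2 later. All its tests in step 3 occur while the other flag is raised. It therefore decides *go* $=0$, a contradiction.

(b) A light active session gives the turn away in step 5. Before the next such session of that server, more than $R/2$ replicas must be changed back, or must have escaped the write. Only glitches and scheduled writes of the other server can cause this, and the heavy session makes at most $R$ such writes.

(c) Suppose one server has no active session, so that it never writes the turn. If the other server has an active session, it hands over the turn and then keeps its flag down. The first server becomes active, a contradiction. If neither has an active session, the turn is constant, and the server that it names becomes active. ∎

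A session is *regular* if it is light and active, and its step 4 overlaps no heavy session on the same client. Heavy sessions and all other active sessions are *irregular*. During step 4 of a regular session, the other server touches the data only through glitches.

### 4. The upper execution

Expand every write made by irregular sessions in Pauli operators. Outside step 4 of regular sessions, the encoded data then undergo only Pauli errors and bit changes. In each term we construct an upper execution as follows.

*Moves.* Each regular session gives one upper move, placed at the start of its step 4. By Lemma 5(a), these are consistently ordered on every block.

*Register faults.* For a given block, a *gap* is the period between consecutive steps 4 of regular sessions that use it. We include the initial and final periods. A gap is *bad* if more than $s$ glitches affect the block, or if an irregular session works on its data.

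After a gap that is not bad, step 4(a) restores the encoded register. After a bad gap, it restores it up to a logical Pauli and a change of bits. We record this as an upper register fault at the end of the gap. In both cases step 4(b) performs the move correctly.

*Slot errors.* Consider two consecutive visits to an upper slot by regular sessions, counting the encoding and the final readout as visits. Their *interval* runs from the time assigned to the first session until the end of the second. The net effect between the visits is a Pauli error on the upper slot. We place it at the start of the interval, just after the move.

The interval is *spoiled* if any of the following holds:

- one of its two sessions contains a glitch;
- a glitch or an irregular session touches one of its $M$ lower slots;
- it lasts more than three upper units.

A spoiled interval gives a defect of price at most $n_{j+1}=n^9$.

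In an unspoiled interval, the error is the one described by Lemma 1. If it is not neutral, its payers are the lower slot errors in this interval. Their total price is at least $b>u$, and each pays at most $1+1/n$ times its price. No lower slot error belongs to two intervals.

This expresses $KXV_j$ as a combination of upper executions. It remains to pay for register faults, stalls and spoiled intervals.

### 5. Counting the remaining defects

Divide each upper unit into $A_{j+1}Q$ *stretches* of $CA_{j+1}Q^2$ lower units. This defines $\tau_{j+1}/\tau_j$. Since $A_{j+1}\le\ell_{j+1}\le n^{2c_1}$, the ratio is at most $n^{c_2}$.

A stretch is *quiet* for a server if its track and the two neighbouring tracks have no control defects. A program cycle then takes at most $CQ^2$ lower units. By Lemmas 4 and 5(c), during a quiet stretch the server comes to rest, completes regular sessions on each client, and refreshes every slot. An upper unit with no quiet stretch is *jammed*.

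Fix an upper box $B$, and let $f$ be the number of lower control defects within distance $r_0$. Below, "near $B$" means within a fixed distance, which may shrink from one step to the next. We choose $r_0$ large enough for these finitely many steps. If a jam occurs near $B$, then

$$f\ge A_{j+1}Q\ge s. \tag{C1}$$

*There are at most $Cf$ glitches near $B$.* Consider one server and one unit. If neither adjacent unit is jammed, apply Lemma 4 between rest times in those units. The initial time and the completed readout also serve as rest times. Otherwise use the bound $C(f+Q)$ and Eq. (C1).

*There are at most $Cf/s$ irregular sessions near $B$.* A session that spans a whole unit implies a jam. There are at most $C$ such sessions near $B$, so Eq. (C1) accounts for them. Every other heavy session contains more than $s$ nearby glitches, and each glitch lies in at most $C$ sessions. Thus there are at most $Cf/s$ heavy sessions. Lemma 5(b) gives the same bound for the light irregular ones.

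*There are at most $Cf/s$ upper control defects in $B$.* An upper stall implies a jam, and so does a gap spanning a whole unit. Every other bad gap contains more than $s$ nearby glitches or the work of a nearby irregular session. By Lemma 5(a) and the definition of regularity, an irregular session makes at most one gap bad on each block.

*At most $Cf$ spoiled intervals start in $B$.* A glitch spoils at most $C$ intervals, and an irregular session spoils at most $CM\le Cs$. If an interval lasts more than three units, the first complete unit after its start is jammed. At most $C$ such intervals per slot start in $B$, and Eq. (C1) gives $A_{j+1}\le f$.

Since $\pi_{j+1}/s=n^9$, all these defects in $B$ have total price at most $Cn^9f$. Split it equally among the $f$ lower control defects. Each lies within distance $r_0$ of at most $C$ boxes, so it pays at most $Cn^9\le\pi_j$. Any one of them has price $\pi_j>u$. This proves Proposition 1. ∎

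## Appendix D: Proof of Proposition 2

We use the following result of Gu, Pattison and Tang (Ref. [23], Section 2 and Theorems 10 and 12) for the quantum Tanner codes of Ref. [22].

There are constants $q,\Delta,\delta>0$ and a family of CSS codes on the groups $G=\mathrm{PSL}_2(q^i)$. Their lengths $\nu=\Delta^2|G|/2$ have bounded consecutive ratios, and their dimension and distance exceed $\delta\nu$. The qubits are the squares

$$\{(g,0),(ag,1),(gb,1),(agb,0)\},$$

where $a$ and $b$ range over generating sets of size $\Delta$. Each vertex meets $\Delta^2$ qubits, called its neighbourhood, and each check is supported in one neighbourhood.

For each error type there is a nonnegative integer potential $U(e)$ with these properties:

1. It is a sum of vertex terms, each determined by the syndrome at that vertex, and it vanishes exactly for zero syndrome.
2. Flipping one qubit changes it by at most two.
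3. If $e$ has weight at most $\delta\nu$ and $U(e)>0$, flipping a subset of some neighbourhood lowers $U$.

A group element can be named by three matrix entries and a constant number of extra bits. Qubits and vertices therefore have names in a range of size $C\nu$. Incidences can be computed by circuits of size polynomial in $\log N$, with the field and generators hardwired.

Our machine has at least $n_0N/4n_J$ slots, because $\ell_J$ is polylogarithmic in $N$. We can thus choose $N/(Cn_J)\le\nu\le N$ and use each qubit's name as a slot address. Each used slot holds a strong code block. For each $1\le i\le\kappa$, the $i$th logical qubits of these blocks form one copy of the Tanner code. Together they store $\kappa\delta\nu\ge N/C$ qubits.

One track covers the whole machine. Its head carries a vertex name $v$, and a transaction does the following:

1. Load the constant number of words needed to evaluate all changes of $U$ under flips in the neighbourhood of $v$.
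2. Apply the strong decoder to each, at one decoder step per trip.
3. In each copy and for each error type, measure the relevant checks and apply a flip that lowers $U$, if one exists.
4. Store the words and advance $v$ cyclically. Invalid names cause no operation on the memory.

There are a constant number of writes per transaction, and the moves have size polynomial in $n_J$. A *sweep* consists of proper transactions running through all names.

Let a stretch be long enough for the head to stabilize and then perform $CN$ sweeps. Let an epoch consist of at least $N+1$ stretches. By Lemmas 2 and 3 and $N\le2^m$, an epoch of $2^{Cm}$ units suffices. For $\delta_1\le1$, every complete epoch contains a stretch without defects.

Call a time *clean* if there is a single token at the start of a transaction and the memory is in the original encoded state, up to a scalar independent of the input. The initial time is clean. We show that a clean time recurs in a defect-free stretch of each epoch.

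Start from the preceding clean time. The intervening defects have total price at most $2\delta_1N$. By Lemma 3, there are at most $C\delta_1N/\pi_J$ stray writes. Expand each as a Pauli error on one word.

A strong decoding can fail only if, since its previous decoding, the word has suffered a stray write or slot errors of total size greater than $10^{-4}n_J$. The number of failures is therefore

$$y\le C\delta_1N/n_J\le C\delta_1\nu .$$

Each failure changes at most one qubit in each Tanner copy, and so raises $U$ by at most two. There are consequently at most $2y$ corrective flips per copy and error type. The error weight never exceeds $(1+2\Delta^2)y$, which is at most $\delta\nu$ for small $\delta_1$.

In the defect-free stretch, the first sweep decodes every word, and no failures occur afterwards. By property 3, each further sweep lowers $U$ unless it is already zero. After at most $2y$ such sweeps the syndrome vanishes. The remaining error has weight below the distance, so it is a stabilizer, and the time is clean.

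Finally, $\mathcal D_J$ runs the track ideally for one more stretch and inverts the encoding. The same argument applies to this last period. ∎

## Appendix E: Bounding the error

### 1. Proof of Proposition 3(a)

Call a level-$j$ execution *$\gamma$-covered* if the price of each defect can be split among boxes within distance $r_0+1$, with each box $B$ receiving at most $\gamma w_j(B)$. The level-0 executions are $1$-covered. Suppose a lower execution is $\gamma$-covered with $\gamma\le2$.

Pass each payment in Proposition 1 to the lower boxes charged by the payer, in proportion, and then to the upper boxes containing them. These lie within distance $r_0+1$ of the upper defect. An upper box $B'$ receives at most $(1+1/n)\gamma W(B')$.

We must remove the charges from boxes with $W<\theta$. The payers of an upper defect have total price greater than $u=n\theta$, and are charged within at most $C$ upper boxes. One of these boxes therefore has $W\ge n\theta/C\ge\theta$. Move to it all of this defect's charge that lies on boxes with $W<\theta$.

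A receiving box collects from at most $C$ boxes. Its additional charge is at most $C\gamma\theta\le(C/n)\gamma W$. Hence the upper execution is $(1+C/n)\gamma$-covered.

For large $n_0$ we have $\prod_j(1+C/n_j)\le2$, so the level-$J$ executions are $2$-covered. Defects in one epoch are charged to at most three epochs. For a good term their total price is thus at most $2\cdot3\cdot\delta_1N/6=\delta_1N$. ∎

### 2. Proof of Proposition 3(b)

For a bounded function $F$ of finitely many $y_B$, let $\mathcal T[F]$ be the averaged series with each term multiplied by $F$.

Prescribe the number $x_B$ of insertions, and the presence or absence of a stall, in each box of a finite set $S$. Sum over everything outside $S$. Between the prescribed insertions we obtain channels, since the corresponding noise terms are simply switched off in $S$. The insertions contribute at most $\prod_B(\varepsilon\tau_0)^{x_B}/x_B!$ in diamond norm. Each prescribed stall has independent probability at most $e^{-\tau_0}$. Thus, for integers $z_B\ge1$,

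$$
\Big\|\mathcal T\Big[\prod_{B\in S}\mathbf 1(y_B=z_B)\Big]\Big\|_\diamond\le\prod_{B\in S}p^{z_B},\qquad p=\varepsilon\tau_0+e^{-\tau_0}\le\sqrt\varepsilon . \tag{E1}
$$

Using $\mathbf 1(y_B=0)=1-\sum_{z\ge1}\mathbf 1(y_B=z)$, expand any $F$ in the products appearing in Eq. (E1). Let $\|F\|$ be the sum of the absolute coefficients, weighted by $\prod_Bp^{z_B}$. Then $\|\mathcal T[F]\|_\diamond\le\|F\|$. This norm is subadditive, and it is multiplicative for functions of disjoint sets of boxes.

Put $\lambda_0=\ln(1/\varepsilon)/(12\pi_0)$ and $\lambda_{j+1}=\lambda_j-1/n_j$. For small $\varepsilon$, all $\lambda_j\ge\lambda_0/2$. Define

$$
Z_j=\sum_{w>0}e^{\lambda_jw}\,\big\|\mathbf 1(w_j(B)=w)\big\| .
$$

Then $Z_0\le\sum_{y\ge1}\varepsilon^{y/4}$ and $\|\mathbf 1(w_j(B)=0)\|\le1+Z_j$.

Let $W$ be the sum of $w_j$ over $v$ distinct boxes. By Eq. (3), these depend on disjoint sets of variables. If $vZ_j\le1$, it follows that

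$$
\sum_{w\ge0}e^{\lambda_jw}\,\|\mathbf 1(W=w)\|\le(1+2Z_j)^v\le e^2 . \tag{E2}
$$

An upper box contains $v_j\le n_j^{c_1+c_2}$ lower boxes. If $v_jZ_j\le1$, Eqs. (3) and (E2) give

$$
Z_{j+1}\le e^{2-\theta/n_j}=e^{2-n_j^2}.
$$

For large $n_0$, this implies $v_{j+1}Z_{j+1}\le1$. The initial condition $v_0Z_0\le1$ holds for small $\varepsilon$. By induction, $Z_J\le e^{2-m^2}$.

An epoch contains at most $2^{Cm}$ level-$J$ boxes, so Eq. (E2) applies to it as well. The indicator $F_i$ that epoch $i$ has weight greater than $\delta_1N/6$ therefore satisfies

$$
\|F_i\|\le e^2e^{-\lambda_0\delta_1N/12}=\eta .
$$

At most $1+t$ epochs meet $[0,t]$, and they involve disjoint variables. The indicator of the terms that are not good is $1-\prod_i(1-F_i)$, whose norm is at most $(1+\eta)^{1+t}-1$. ∎
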